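\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\B}{\mathbb B}
\newcommand{\RP}{\mathbb{RP}}\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Free boundary minimal surfaces of every topological type\\ in mean convex three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact, orientable three-manifold with nonnegative scalar curvature and strictly mean convex boundary contains embedded free boundary minimal surfaces of every genus and every number of boundary components, provided that its stable minimal surfaces are strictly stable. The areas are bounded independently of the topological type. In particular, the conclusion holds for an open and dense set of strictly mean convex domains in $\R^3$, whatever their topology. No symmetry, convexity or lower Ricci bound is assumed.
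\end{abstract}

\section{Introduction}

Which compact surfaces occur as free boundary minimal surfaces in a given three-manifold? In the Euclidean unit ball every orientable surface with boundary does, by Karpukhin--Kusner--McGrath--Stern \cite{KKMS}. Their method, the equivariant optimisation of Steklov eigenvalues, is tied to the round ball. For ambient manifolds without symmetry, the literature covers the two simplest types. Discs were found in convex bodies by Gr\"uter--Jost \cite{GJ}, and in all strictly mean convex balls by Sarnataro--Stryker--Wang--Zhou \cite{SSWZ}. Annuli were found by Maximo--Nunes--Smith \cite{MNS} and Ko--Shao \cite{KS}, assuming nonnegative Ricci curvature and strictly convex boundary.

The natural tool is the min-max theory of Simon--Smith. Franz and Schulz \cite{FS} showed that, when the ambient boundary is strictly mean convex, the first Betti number cannot increase in the limit of a min-max sequence. Prescribing the type requires the opposite inequality, and there are two obstacles. First, topology can concentrate at points and disappear. Second, mean convex manifolds may contain stable surfaces, and a min-max sequence may converge to several copies of one of them, with all its topology hidden in the necks between the sheets. The second obstacle is absent in three-spheres of positive Ricci curvature. There Chu \cite{Chu} overcame the first one and obtained closed minimal surfaces of every genus, building on \cite{CL,CLW}.

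In this article we overcome both obstacles in the free boundary setting.

\subsection{Notation and convention}

Throughout, $M$ is a compact, connected, orientable Riemannian three-manifold with nonempty, strictly mean convex boundary. Free boundary minimal surfaces are understood to be compact, connected and properly embedded, with nonempty boundary. A connected orientable surface has \emph{type} $(g,b)$ if it has genus $g$ and $b$ boundary components. We write $|\Sigma|$ for the area of $\Sigma$ and $B_r(E)$ for the $r$-neighbourhood of a set $E$. Homology has coefficients in $\Z_2$ unless stated otherwise.

Let $S$ be a possibly noncompact surface. A \emph{relative cycle} in $S$ is a loop or an arc with both ends on $\partial S$. The \emph{rank} $\varrho(S)$ is the rank of the intersection pairing
\[
H_1(S)\times H_1(S,\partial S)\to\Z_2 .
\]
It equals the first Betti number $\beta_1(S)$ if $S$ is compact. It does not increase when we pass to an open subset, and it does not change when we remove finitely many points.

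\subsection{Min-max theory}

We use the families with point singularities from \cite{CL,KS}.

\begin{definition}
A \emph{punctate surface} is a closed, possibly empty set $\Sigma\subset M$ of finite area which, away from finitely many points, is a smooth, properly embedded surface transverse to $\partial M$ and divides $M$ into two \emph{sides}. Its smooth part is $\Sigma^\reg$, and $\varrho(\Sigma):=\varrho(\Sigma^\reg)$.

A \emph{family} $\Phi$ assigns a punctate surface to each point $\xi$ of a finite simplicial complex, with closed graph and continuous area. We require that $\Phi(\zeta)\to\Phi(\xi)$ smoothly as $\zeta\to\xi$, away from a uniformly bounded number of \emph{exceptional points} of $\Phi(\xi)$.

An \emph{isotopy} is a continuous family of diffeomorphisms $\phi_\xi$ of $M$ which is homotopic to the identity. The \emph{width} of $\Phi$ is the infimum of $\max_\xi|\phi_\xi(\Phi(\xi))|$ over all isotopies.
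\end{definition}

Neighbourhoods of a surface refer to simultaneous convergence as varifolds and as relative cycles modulo $2$. Families are continuous in this sense.

\begin{definition}
A ball $M$ has property $(\mathrm U_L)$ if it contains neither a stable free boundary minimal surface of area at most $L$, nor a nonzero stationary integral varifold of mass at most $L$ supported in its interior.
\end{definition}

We record three standard facts about this property.
\begin{enumerate}[label=(\alph*),nosep]
\item It is an open condition on the metric, by the curvature estimates of \cite{GLZ} and the compactness of integral varifolds.
\item It forces any two free boundary minimal surfaces of area at most $L$ to intersect. Otherwise, minimising area between them would give a stable one or a closed one.
\item If metrics converge smoothly to one with $(\mathrm U_L)$, then free boundary minimal surfaces for these metrics, with area at most $L$ and bounded $\beta_1$, subconverge smoothly with multiplicity one. Indeed, their index is bounded \cite{Lima}, and higher multiplicity would make the limit stable \cite{ACS,SSWZ}.
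\end{enumerate}

We call a metric \emph{generic} if its free boundary minimal surfaces are nondegenerate and their areas are linearly independent over $\mathbb Q$. Such metrics are dense (see \cite{ACS} and \cite[\S8]{MN}). The following known statement is the only form of the min-max theorem that we use, and we do not reprove it.

\begin{theorem}[Min-max]\label{thm:minmax}
Let $M$ be a ball with a generic metric satisfying $(\mathrm U_L)$, and let $\Phi$ be a family of width $c$ with $0<c<L$. Then $c=|\Gamma|$ for a free boundary minimal surface $\Gamma$. Moreover, for every neighbourhood $\cN$ of $\Gamma$ there are an isotopy and a number $\eta>0$ such that, after the isotopy, all members of area at least $c-\eta$ lie in $\cN$.
\end{theorem}

The existence of a limit whose unstable components have multiplicity one is \cite[Theorem~1.3]{SSWZ}, which builds on \cite{GJ,Li,WZ}. By (b), the limit is connected. By genericity, $\Gamma$ is the only integer combination of minimal surfaces with mass $c$, so the second assertion is the deformation theorem of Marques--Neves \cite[\S4]{MN}. Both steps were carried over to punctate families in \cite{CL} and, with free boundary, in \cite{KS}. The curvature assumptions of those two papers serve to exclude stable and disconnected limits, which is done here by $(\mathrm U_L)$.

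\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $M$ have nonnegative scalar curvature. Assume that every two-sided stable minimal surface in $M$, closed or with free boundary, is strictly stable. (This includes double covers of embedded one-sided surfaces.) Then there is a constant $\Lambda$ such that, for all $g\geq0$ and $b\geq1$, $M$ contains a free boundary minimal surface of type $(g,b)$ and area at most $\Lambda$.
\end{theorem}

We deduce this from a statement about balls which involves no curvature assumption. Let $D_t=\B^3\cap\{z=t\}$, where $\B^3$ is the closed Euclidean unit ball. The \emph{disc width} of a ball $M$ is
\[
W:=\inf\ \max_{t\in[-1,1]}|\Theta_t(D_t)|,
\]
where the infimum is over continuous paths of diffeomorphisms $\Theta_t\colon\B^3\to M$.

\begin{theorem}\label{thm:ball}
Let $M$ be a ball satisfying $(\mathrm U_L)$ for some $L>2W$. Then $M$ contains a free boundary minimal surface of every type $(g,b)$, with area at most $2W$.
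\end{theorem}

We do not know whether the strict stability assumption in Theorem~\ref{thm:main} can be removed. Remark~\ref{rem:sharp} shows that degenerate stable discs do invalidate Theorem~\ref{thm:ball}.

The proof has three parts.
\begin{itemize}[nosep]
\item If no minimal surface of type $(g,b)$ exists, then every family of that type can be deformed into one of smaller rank (Sections~\ref{sec:crush} and~\ref{sec:descent}). This follows the repetitive min-max scheme of \cite{CL,CLW,KS}, with their surgeries replaced by maps that crush small balls.
\item We construct a family of each type for which such a deformation is impossible (Section~\ref{sec:family}). The idea of recording which homology classes survive is Chu's \cite{Chu}. We exploit it by taking iterated boundaries along a flag of faces, in the spirit of Bahri--Coron \cite{BC}.
\item We remove all stable surfaces by cutting along them and attaching long cylinders (Section~\ref{sec:ends}). This device is due to Song \cite{Song}, and was adapted to free boundaries in \cite{Wang,SSWZ}. It applies because our family has area close to $2W$ for every type.
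\end{itemize}

\section{Direct applications}

\paragraph{Euclidean domains.}

\begin{corollary}\label{cor:euclid}
Among the bounded, smooth, strictly mean convex domains in $\R^3$, there is a $C^\infty$-open and dense set of domains which contain free boundary minimal surfaces of every type.
\end{corollary}

\begin{proof}
There are no closed minimal surfaces in $\R^3$. By \eqref{eq:stable} below, two-sided stable free boundary minimal surfaces are discs of bounded boundary length, hence of bounded area. By \cite{GLZ} they form a compact set, locally uniformly in the domain. The absence of degenerate stable discs is therefore an open condition, and it remains to show that it is dense.

Let $\Gamma$ be a degenerate stable disc with unit normal $\nu$. Its Jacobi fields are the multiples of a positive function $\varphi$. By Lyapunov--Schmidt reduction, the minimal discs near $\Gamma$ in nearby domains correspond to the zeros of a smooth function $a$ of one variable, and the nondegenerate ones correspond to simple zeros. Move the boundary of the domain with a normal speed $\psi$ such that $\psi=0$ and $\partial_\nu\psi>0$ along $\partial\Gamma$. This changes $a$ at the rate $\pm\int_{\partial\Gamma}\varphi\,\partial_\nu\psi\neq0$. Finitely many such neighbourhoods contain all degenerate stable discs of all nearby domains. By Sard's theorem, almost every small linear combination of the corresponding perturbations removes them.
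\end{proof}

\paragraph{Positive scalar curvature.}
By the bumpy metric theorems \cite{W17,ACS}, Theorem~\ref{thm:main} applies to a Baire generic metric of positive scalar curvature and strictly mean convex boundary, on every compact orientable three-manifold that admits one. No perturbation is needed when there are no stable surfaces at all, as in strictly convex domains.

\begin{remark}\label{rem:sharp}
Let $M\subset\R^3$ be a solid vertical cylinder of radius $1$ and length $\ell$, closed smoothly by two fixed convex caps. Then $W\leq\pi$. Fix $A>0$. By the monotonicity formula, a free boundary minimal surface of area at most $A$ misses one of the caps if $\ell$ is large. The maximum principle for the height function, applied at the point closest to that cap, shows that the surface is a horizontal disc. Hence no area bound in terms of $W$ alone can hold in the presence of degenerate stable discs.
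\end{remark}

\section{Crushing}\label{sec:crush}

Let $\chi$ be a smooth, nonincreasing function which equals $1$ exactly on $[0,1]$ and vanishes on $[2,\infty[$. Consider the maps
\[
w\mapsto\bigl(1-s\chi(|w|/\rho)\bigr)w,\qquad s\in[0,1],
\]
in normal coordinates around an interior point, or in Fermi coordinates around a boundary point. They are diffeomorphisms for $s<1$. For $s=1$ the ball $\{|w|\leq\rho\}$ is sent to a point, and its complement is mapped diffeomorphically.

For each $p\in M$ and small $r>0$ we thus obtain uniformly Lipschitz maps $\kappa_{p,r,s}\colon M\to M$, supported in $B_{20r}(p)$, such that $\kappa_{p,r,1}$ sends $B_r(p)$ to a point. We use a boundary half-ball when $p$ is within $4r$ of $\partial M$.

\begin{definition}
A \emph{deformation} $\phi_\xi$ is a finite composition of isotopies and of maps $\kappa_{p,r,s(\xi)}$, where the functions $s$ are continuous. A set is \emph{crushed} by $\phi_\xi$ if $d\phi_\xi$ vanishes on it.
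\end{definition}

The map $\phi_\xi$ sends its crushed set to finitely many points, and it is a diffeomorphism from the complement of that set onto the complement of these points. The area of $\phi_\xi(\Phi(\xi))$ is the integral of the tangential Jacobian over $\Phi(\xi)$. Consequently $\phi_\xi(\Phi(\xi))$ is again a family, and it is homotopic to $\Phi$ as a family of cycles.

Up to finitely many points, the smooth part of the new surface is an open subset of $\Phi(\xi)^\reg$. Hence \emph{deformations never increase the rank}. A deformation over a subcomplex extends to the whole complex, factor by factor.

\begin{lemma}\label{lem:crush}
Given $M$ and $d,N\in\mathbb N$, there is $K$ such that the following holds for all small $r>0$. Let $X$ be a complex of dimension at most $d$, let $C\subset X$ be closed and let $O\supset C$ be open. Suppose that each $\xi\in C$ comes with a neighbourhood $O_\xi$ and a set $E_\xi\subset M$ of at most $N$ points. Then there is a deformation $\phi$, equal to the identity outside $O$, such that:
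\begin{enumerate}[label=\normalfont(\roman*),nosep]
\item every $\zeta$ in a neighbourhood of $C$ lies in some $O_\xi$ for which $\phi_\zeta$ crushes $B_r(E_\xi)$;
\item every $\phi_\zeta$ is $K$-Lipschitz, moves points by at most $Kr$, and is the identity outside at most $K$ balls of radius $Kr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $C$ by finitely many open sets $V_\alpha\subset O\cap O_{\xi_\alpha}$, coloured with $d+1$ colours so that sets of the same colour are disjoint. Choose cut-off functions $s_\alpha$ supported in $V_\alpha$ with $\max_\alpha s_\alpha=1$ near $C$.

Number the pairs consisting of a colour and an index $i\leq N$ by $j=1,\dots,N(d+1)$, and put $r_j=100^jr$. At stage $j$ apply $\kappa_{p,r_j,s_\alpha(\zeta)}$, where $\alpha$ runs through the sets of the given colour and $p$ is the $i$th point of $E_{\xi_\alpha}$. For each $\zeta$, at most one map per stage differs from the identity, which gives (ii). The earlier stages move points by at most $41r_{j-1}$ in total, so they map $B_r(p)$ into $B_{r_j}(p)$. This gives (i).
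\end{proof}

\begin{corollary}\label{cor:crush}
In Lemma~\ref{lem:crush}, let $\Phi$ be a family over $X$. Suppose that each $E_\xi$ contains the exceptional points of $\Phi(\xi)$, and that $\Phi(\xi)\setminus\overline{B_{r/2}(E_\xi)}$ has rank less than $\beta$. Then $\phi$ can be chosen so that the deformed family has rank less than $\beta$ near $C$.
\end{corollary}

\begin{proof}
By smooth convergence, $\Phi(\zeta)\setminus\overline{B_r(E_\xi)}$ embeds as an open subset of $\Phi(\xi)\setminus\overline{B_{r/2}(E_\xi)}$ for all $\zeta$ in a neighbourhood $O_\xi$ of $\xi$.
\end{proof}

\section{Topological descent}\label{sec:descent}

In this section $M$ is a ball.

\subsection{Lifting lemma}

The first part of the next lemma is an elementary, multiplicity one analogue of the lifting lemmata in \cite{FS}. The second part is a free boundary version of the short loop estimate of \cite{CLW}.

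\begin{lemma}\label{lem:lift}
Let $\Gamma$ be a free boundary minimal surface or the empty set, and let $r>0$. There is a neighbourhood $\cN$ of $\Gamma$ in which every punctate surface $\Sigma$ has the following properties.
\begin{enumerate}[label=\normalfont(\roman*),nosep]
\item There are linear maps $H_1(\Gamma)\to H_1(\Sigma^\reg)$ and $H_1(\Gamma,\partial\Gamma)\to H_1(\Sigma^\reg,\partial\Sigma^\reg)$ which preserve the intersection numbers of loops with loops and of loops with relative cycles. In particular, $\beta_1(\Gamma)\leq\varrho(\Sigma)$.
\item If $\beta_1(\Gamma)<\varrho(\Sigma)$, then $\Sigma^\reg$ contains a loop and a relative cycle with odd intersection number, one of which has diameter less than $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify a neighbourhood of $\Gamma$ with $\Gamma\times[-h,h]$, where $h\ll r$. Choose a graph $G\subset\Gamma$ which meets $\partial\Gamma$ transversally, in free ends of edges, and each of whose edges has an interior vertex. We require that $G$ cuts $\Gamma$ into discs of diameter much less than $r$, each meeting $\partial\Gamma$ in at most one arc. We also require that $G$ contains pairwise transverse representatives of bases of $H_1(\Gamma)$ and $H_1(\Gamma,\partial\Gamma)$.

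Extend the walls $G\times[-h,h]$ to a two-complex $\mathcal W$, transverse to $\partial M$, by adding faces disjoint from $\Gamma$. Do this so that all faces and all components of $M\setminus\mathcal W$ have diameter less than $r/2$. We disregard the edges lying in $\partial M$. The edges meeting $\Gamma$ are then the \emph{vertical} ones over the interior vertices of $G$.

Move $\mathcal W$ by diffeomorphisms $\theta$ from a small finite-dimensional family, whose generators span $TM$ in the interior and $T\partial M$ on the boundary. As $\Sigma\to\Gamma$, the coarea formula and varifold convergence show that the average of $\#(\Sigma\cap\theta(e))$ over $\theta$ tends to $1$ for vertical edges $e$, and to $0$ for all other edges. Since the sides of $\Sigma$ converge in $L^1$, the ends of each vertical edge lie on opposite sides of $\Sigma$ for most $\theta$. Hence for some $\theta$ the complex $\theta(\mathcal W)$ is in general position with respect to $\Sigma$ and avoids its singular points, each vertical edge meets $\Sigma$ exactly once, and no other edge meets $\Sigma$.

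It follows that $G':=\Sigma\cap\theta(\mathcal W)$ consists of a copy of $G$, with the same cyclic order at each vertex, together with relative cycles lying in single faces. Lifting the chosen representatives to this copy proves (i).

Suppose that the conclusion of (ii) fails. Every relative cycle in $G'$ is a sum of the $\beta_1(\Gamma)$ lifted basis elements of $H_1(\Gamma,\partial\Gamma)$, of lifted boundaries of the discs of $\Gamma\setminus G$, and of cycles in single faces. The last two kinds have diameter less than $r$, so they pair to zero with all loops.

Let $c\in H_1(\Sigma^\reg)$ pair to zero with the lifted basis elements. Then $c$ pairs to zero with all relative cycles in $G'$. By Lefschetz duality it is represented in $\Sigma^\reg\setminus G'$, hence by a sum of loops of diameter less than $r$. So $c$ pairs to zero with everything. This shows $\varrho(\Sigma)\leq\beta_1(\Gamma)$.
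\end{proof}

\subsection{Local min-max}

The next lemma is the free boundary version of White's strong minimax property \cite{W94} (see also \cite[\S6]{MN}). The penalisation in its proof follows \cite{AFM}.

\begin{lemma}\label{lem:local}
Let $\Gamma$ be a nondegenerate free boundary minimal surface of index $k\geq1$. There are diffeomorphisms $F_v$, depending smoothly on $v$ in the closed unit ball of $\R^k$ and with $F_0=\mathrm{id}$, a number $c_0>0$, and a neighbourhood $\cN$ of $\Gamma$ such that the following holds for all $\Sigma\in\cN$. The function $v\mapsto|F_v(\Sigma)|$ is strictly concave, it is at most $|\Gamma|-c_0$ where $|v|=1$, and its maximum is at least $|\Gamma|$.
\end{lemma}

\begin{proof}
Let $\varphi_1,\dots,\varphi_k$ be orthonormal eigenfunctions spanning the negative space of the index form, extended smoothly to $M$. Extend the unit normal of $\Gamma$ to a vector field $\nu$ which is tangent to $\partial M$ and has length at most $1$. Let $F_v$ be the flow of $\sum v_j\varphi_j\nu$ for a fixed short time. The first two assertions hold for $\Gamma$ by the second variation formula, and for nearby varifolds by continuity.

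Let $\Omega_0$ be a side of $\Gamma$. For sets $\Omega$ of finite perimeter put
\[
\pi(\Omega)=\Bigl(\int_\Omega\varphi_j-\int_{\Omega_0}\varphi_j\Bigr)_{j\leq k},\qquad
\mathcal E(\Omega)=\operatorname{Per}(\Omega)+A\,|\pi(\Omega)|^2 ,
\]
where the perimeter is measured in the interior of $M$. For large $A$ the second variation of $\mathcal E$ at $\Omega_0$ is positive definite. So $\Omega_0$ minimises $\mathcal E$ among $C^1$-small graphs.

We claim that it also minimises $\mathcal E$ in an $L^1$-neighbourhood. Otherwise, for every $\sigma>0$, a minimiser of
\[
\mathcal E(\Omega)+A'\bigl(\operatorname{vol}(\Omega\triangle\Omega_0)-\sigma\bigr)_+
\]
has value less than $|\Gamma|$. The divergence theorem for $\nu$ gives $\operatorname{Per}(\Omega)\geq|\Gamma|-C\operatorname{vol}(\Omega\triangle\Omega_0)$. So for fixed $A'>C$ these minimisers converge to $\Omega_0$ as $\sigma\to0$. They are almost minimisers of the perimeter with uniform constants. By regularity up to the boundary \cite{DPM}, they converge as $C^1$ graphs, which is a contradiction.

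Finally, $v\mapsto\pi(F_v(\Omega_0))$ has a nondegenerate zero at the origin. Hence, if $\Sigma$ has a side $\Omega$ close to $\Omega_0$, then $\pi(F_v(\Omega))=0$ for some small $v$. For this $v$ we obtain $|F_v(\Sigma)|\geq|\Gamma|$.
\end{proof}

The maximum point $v_*(\Sigma)$ in Lemma~\ref{lem:local} depends continuously on $\Sigma$, and it is nonzero whenever $|\Sigma|<|\Gamma|$.

\subsection{Lowering the rank}

\begin{proposition}\label{prop:descent}
Let the metric be generic and satisfy $(\mathrm U_L)$, and let $\beta=2g+b-1\geq1$. Let $\Phi$ be a family over $P$, with areas less than $L$, obtained by deforming a family of smooth surfaces of type $(g,b)$. Suppose that no free boundary minimal surface of type $(g,b)$ has area less than $L$. Then $\Phi$ can be deformed so that all its members have rank less than $\beta$.
\end{proposition}

\begin{proof}
Consider pairs consisting of a deformation of $\Phi$ and a subcomplex $Y$ of a subdivision of $P$, such that the rank is less than $\beta$ outside $Y$ and the width $c$ over $Y$ is less than $L$. One such pair is $(\Phi,P)$.

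If $c>0$, then $c=|\Gamma|$ as in Theorem~\ref{thm:minmax}. Up to finitely many points, the smooth part of each member is an open subset of a surface $S$ of type $(g,b)$. By Lemma~\ref{lem:lift}(i), $H_1(\Gamma)$ injects into $H_1(S)$, preserving the intersection form. If this map were bijective, $\Gamma$ would have type $(g,b)$. So $\beta_1(\Gamma)<\beta$. By compactness and nondegeneracy, only finitely many values of $c$ occur. Choose a pair with the least value, and call its family $\Phi$ again.

We will use the following observation. Suppose that a ball contains one of the two curves given by Lemma~\ref{lem:lift}(ii). That curve is nonzero in $H_1(S)$ or in $H_1(S,\partial S)$, and it is disjoint from all cycles outside the ball. So removing the ball makes the rank less than $\beta$.

\emph{Claim.} $c=0$.

Suppose that $c=|\Gamma|>0$. By $(\mathrm U_L)$, $\Gamma$ is unstable, so Lemma~\ref{lem:local} applies. Let $N-1$ bound the number of exceptional points, and let $K$ be the constant of Lemma~\ref{lem:crush}. Choose first $r$, and then $\cN$, so small that the following holds for all $\Sigma\in\cN$ and all $v$:
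\begin{itemize}[nosep]
\item any $K$ balls of radius $Kr$ contain less than $c_0/(2K^2)$ of the area of $F_v(\Sigma)$;
\item if $\varrho(\Sigma)=\beta$, then $F_v$ maps the short curve from Lemma~\ref{lem:lift}(ii) into a ball of radius $r/2$.
\end{itemize}
After an isotopy, Theorem~\ref{thm:minmax} provides $0<\eta<c_0$ such that the members over
\[
C:=\{\xi\in Y:|\Phi(\xi)|\geq c-\eta\}
\]
lie in $\cN$. By compactness there is $\tau>0$ such that $|v_*|>3\tau$ at all points of $C$ where $|\Phi|\leq c-\eta/2$. Put $C_i=\{\xi\in C:|v_*|\leq i\tau\}$ for $i=1,2$.

Let $s\colon Y\to[0,1]$ be continuous, supported in $\{|\Phi|>c-\eta,\ v_*\neq0\}$, and equal to $1$ on $\{|\Phi|\geq c-\eta/2,\ |v_*|\geq\tau\}$. Apply $F_v$ with $v=-sv_*/|v_*|$. By concavity no area increases, and the area is at most $c-c_0$ wherever $s=1$.

Next apply Corollary~\ref{cor:crush} to the closed set $C_2$ and the open set $\{\xi\in C:|v_*|<3\tau\}$. For $E_\xi$ take the exceptional points and, if the rank is $\beta$, the centre of a ball containing the short curve. This makes the rank less than $\beta$ over $C_2$, and it increases areas by less than $c_0/2$. Outside $C_1$, crushing takes place only where $s=1$. Hence all members over $Y\setminus C_1$ now have area at most $c-\eta/2$. Any subcomplex $Y'$ with $Y\setminus C_2\subset Y'\subset Y\setminus C_1$ contradicts the minimality of $c$. The claim follows.

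After an isotopy, all members over $Y$ therefore have arbitrarily small area. Lemma~\ref{lem:lift}(ii) with $\Gamma=\emptyset$ and Corollary~\ref{cor:crush} complete the proof.
\end{proof}

\section{Surfaces of prescribed type in a ball}\label{sec:family}

In this section we prove Theorem~\ref{thm:ball}. Fix $L'$ with $2W<L'<L$. By facts (a) and (c), it suffices to find a surface of type $(g,b)$ and area less than $L'$ under the assumption that the metric is generic. Choose $\Theta_t$ with $2|\Theta_t(D_t)|<L'$ for all $t$, and identify $M$ with $\B^3$ by $\Theta_0$.

The family $\Theta_t(D_t)$ has positive width, and its members have rank $0$. So Theorem~\ref{thm:minmax} and Lemma~\ref{lem:lift}(i) yield a disc. From now on let $\beta=2g+b-1\geq1$, and put
\[
n=\max\{2,2g+1\},\qquad m=\beta-(n-1),\qquad d=n-2+2m .
\]
The proof has four steps.
\begin{enumerate}[label=(\Roman*),nosep]
\item Describe a four-parameter \emph{sweepout} by quadrics, whose annuli essentially form one cell $Q_0$.
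\item Construct a \emph{cell} $P$ of surfaces of type $(g,b)$ which has $Q_0$ as a face.
\item Estimate the \emph{area} and, arguing by contradiction, lower the rank over $P$.
\item Control the \emph{topology} along a flag of faces, and obtain an impossible sweepout of rank $0$.
\end{enumerate}
We choose small constants in the order $\eta,\delta,\epsilon$. The letter $C$ denotes constants depending only on $g$ and $b$.

\paragraph{(I) The sweepout.}
For $[a_0:\dots:a_4]\in\RP^4$, let $\Psi$ be the zero set in $\B^3$ of
\[
a_0+a_1x+a_2y+a_3z+a_4(z^2-\epsilon y^2+\epsilon\delta x^2).
\]
The quadratic part has distinct nonzero eigenvalues. So each member has a bounded number of singular points and of tangencies with $\partial\B^3$. Since areas in small balls are uniformly small by Crofton's formula, $\Psi$ is a family.

Let $\lambda$ be the degree one cohomology class which records whether a loop of surfaces interchanges the two sides. On $\RP^4$ it is the generator, so $\lambda^4\neq0$.

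For $(y_0,t)$ in the open unit disc put $\ell=(1-y_0^2-t^2)^{1/2}$. We call $[-\ell,\ell]\times\{(y_0,t)\}\subset D_t$ the \emph{chord}. Let $Q_0\subset\RP^4$ be the closed four-ball of members
\begin{equation}\label{eq:annuli}
(z-t)^2=\epsilon\bigl((y-y_0)^2-\delta(x-s_1)(x-s_2)\bigr)
\end{equation}
with $s_1+\ell\geq\eta$, $s_2-s_1\geq\eta$ and $\ell-s_2\geq(n-1)\eta$. For small $\delta$ and $\epsilon$ these are annuli. Each consists of two nearly horizontal sheets, joined along thin notches around $[-\ell,s_1]$ and $[s_2,\ell]$.

\begin{lemma}\label{lem:outside}
If $\delta$ and $\epsilon$ are small, then every member of $\Psi$ outside the interior of $Q_0$ has rank $0$ after the removal of at most four balls of radius $n\eta$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $\delta,\epsilon\to0$. We pass to subsequences freely. The normalised polynomials converge to some $F\neq0$ in the span of $1,x,y,z,z^2$.

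Suppose first that $F$ is not a multiple of $(z-t)^2$ with $|t|<1$. Its zero set in $\B^3$ is at most a point, or lies in one or two parallel planes, or lies in a parabolic cylinder. Each loop in it bounds a disc in the convex hull of the loop, so its rank is $0$. The convergence is smooth away from at most four points of tangency, which gives a contradiction.

Hence the members have the form $(z-t_i)^2=f_i(x,y)$ with $f_i\to0$ and $t_i\to t$, where $|t|<1$. The normalised $f_i$ converge to a convex function $f\neq0$ in the span of $1,x,y,y^2$. After vertical stretching, the members converge to the surface $\{z^2=f\}$ over $D_t$. Suppose that $f$ is not a multiple of $(y-y_0)^2$ with $y_0^2+t^2<1$. Then $\{f<0\}$ is empty, or convex and unbounded. So the limit has rank $0$ and at most four singular or tangency points, and we again reach a contradiction.

Hence $f_i$ is a positive multiple of $(y-y_i)^2-p_i(x)$ with $p_i\to0$. The normalised $p_i$ converge to a convex polynomial $p\neq0$ of degree at most two. Away from the ends of the chord and from a double zero of $p$, the members are doubles of the disc slit along the part of the chord where $p>0$. They have rank $0$ there unless $p$ has two simple zeros inside the chord.

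In this last case the members are annuli of the form \eqref{eq:annuli}, and one of the three subintervals of the chord has length at most $(n-1)\eta$. Over that subinterval lies either a core curve or a spanning arc of the annulus. Removing a ball around it leaves rank $0$.
\end{proof}

\paragraph{(II) The cell.}
Let $P$ be the set of $\xi=(y_0,t,s_1,\dots,s_n,u_1,\dots,u_{2m})$ with
\begin{equation}\label{eq:cell}
s_{i+1}-s_i\geq\eta\quad(0\leq i\leq n),\qquad u_{i+1}-u_i\geq\eta\quad(0\leq i\leq2m),
\end{equation}
where $s_0=-\ell$, $s_{n+1}=\ell$, $u_0=0$ and $u_{2m+1}=1$. Since $\ell$ is concave, $P$ is a convex body of dimension $4+d$.

For $\xi\in P$ we cut out a region $R_\xi\subset D_t$ as follows. First remove $\{(y-y_0)^2<\delta p_\xi(x)\}$. Here $p_\xi$ is a smooth function which is positive at $-\ell$ and whose zeros are exactly the simple zeros $s_1,\dots,s_n$. For small $\delta$, this removes thin neighbourhoods of the intervals $[s_0,s_1],[s_2,s_3],\dots$ of the chord. We obtain two notches at the boundary if $g=0$, and one notch and $g$ interior holes if $g\geq1$.

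Next let $\sigma\colon[0,1]\to\partial D_t$ start at the left end of the chord and run clockwise at constant speed. It stops at the right end of the chord if $g=0$, and it makes a full turn if $g\geq1$. Remove $m$ further thin notches along the arcs $\sigma([u_{2i-1},u_{2i}])$, disjoint from the previous cuts.

Write $R_\xi=\{f_\xi\geq0\}$, where $f_\xi$ depends smoothly on $\xi$, has $0$ as a regular value, and has zero set transverse to $\partial D_t$. For small $\epsilon$,
\[
\Sigma_\xi:=\{(z-t)^2=\epsilon f_\xi(x,y)\}\cap\B^3
\]
is a smooth surface of type $(g,b)$, the double of $R_\xi$ along its cuts.

Each interval in \eqref{eq:cell} determines a curve on $\Sigma_\xi$.
\begin{itemize}[nosep]
\item Over $[u_{2i-2},u_{2i-1}]$ lies a boundary component $\gamma_i$, for $1\leq i\leq m+1$. If $g=0$, there is one more boundary component $\gamma_0$.
\item Over $[u_{2i-1},u_{2i}]$ lies the rim $\alpha_i$ of a notch, which is an arc from $\gamma_i$ to $\gamma_{i+1}$.
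\item Over $[s_i,s_{i+1}]$ lies a relative cycle $c_i$. It is the rim of the cut if $i$ is even, and the double of the segment if $i$ is odd. (If the last segment runs into a notch, we stop it there, tilting it slightly if necessary.)
\end{itemize}
The curves $c_1,\dots,c_{n-1}$ are loops. Put $e_j=\gamma_{j+1}+\dots+\gamma_{m+1}$ for $1\leq j\leq m$. For loops $c_j$ and $e_j$, the intersection numbers are
\begin{equation}\label{eq:int}
c_j\cdot c_i=1\iff|i-j|=1,\qquad c_j\cdot\alpha_i=0,\qquad e_j\cdot\alpha_i=1\iff i=j .
\end{equation}
Thus $c_1,\dots,c_{n-1},e_1,\dots,e_m$ is a basis of $V:=H_1(\Sigma_\xi)$. Since $P$ is contractible, we regard $V$ as independent of $\xi$.

Each curve corresponds to the facet of $P$ on which its inequality is an equality. On that facet the curve has diameter at most $C\eta$. Define faces $P=Q_d\supset Q_{d-1}\supset\dots\supset Q_0$ by imposing equality successively for
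\begin{equation}\label{eq:flag}
\gamma_{m+1},\ \alpha_m,\ \gamma_m,\ \alpha_{m-1},\ \dots,\ \gamma_2,\ \alpha_1,\ c_n,\ c_{n-1},\ \dots,\ c_3 .
\end{equation}
Each $Q_j$ is a ball of dimension $4+j$, bounded by its remaining facets.

The last face is parametrised by $(y_0,t,s_1,s_2)$ and coincides with the set $Q_0$ of step (I). On it, all the extra holes and notches are within $C\eta$ of the ends of the chord. By a partition of unity we may therefore choose $p_\xi$ and $f_\xi$ so that, for $\xi\in Q_0$, the surfaces $\Sigma_\xi$ and $\Psi(\xi)$ agree outside two balls of radius $C\eta$.

Let $X=P\cup_{Q_0}\RP^4$. Using Lemma~\ref{lem:crush} repeatedly in the Euclidean metric, we construct a deformation over $X$ which crushes:
\begin{itemize}[nosep]
\item over $Q_0$, the two balls just mentioned;
\item over each facet of $P$, the corresponding curve;
\item over $\RP^4\setminus\operatorname{int}Q_0$, enough balls to make the rank $0$ (Lemma~\ref{lem:outside} and Corollary~\ref{cor:crush}).
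\end{itemize}
Each application moves points by at most $C\eta$, so all radii can be taken to be at most $C\eta$. The images of $\Sigma_\xi$ and $\Psi(\xi)$ agree over $Q_0$, and together they form a family over $X$.

\paragraph{(III) The area.}
Extend the coordinate $t$ from $P$ to a continuous function $X\to[-1,1]$, and apply the isotopy $\Theta_t$. As $\epsilon\to0$, the surface $\Sigma_\xi$ converges to twice $R_\xi\subset D_t$ as a varifold, uniformly in $\xi\in P$. In particular, the crushing adds at most $C\eta^2$ to its Euclidean area. So, if $\eta$ and then $\delta,\epsilon$ are small enough, all members over $P$ have area less than $L'$ in $M$.

Suppose that $M$ contains no free boundary minimal surface of type $(g,b)$ and area less than $L'$. By Proposition~\ref{prop:descent}, a further deformation makes the rank less than $\beta$ over all of $P$. Extend it to $X$, and call the resulting family $\Phi$.

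\paragraph{(IV) The topology.}
For $\xi\in P$, let $\Sigma_\xi^\circ$ be the open subset of $\Sigma_\xi$ which is not crushed by the total deformation. Its rank is $\varrho(\Phi(\xi))$. Call a component of $\Sigma_\xi^\circ$ an \emph{anchor} if it contains a loop homologous to $c_1$ in $\Sigma_\xi$, together with a relative cycle crossing that loop an odd number of times. The \emph{label} of $\xi$ is the pair $(U,\cB)$, where
\[
U=\text{image of }H_1(\Sigma^\circ_\xi)\text{ in }V,\qquad \cB=\{i:\gamma_i\text{ meets an anchor}\}.
\]
We order labels by inclusion. Compact curves in $\Sigma_\xi^\circ$ persist for nearby parameters, so the label can only increase in a neighbourhood of any $\xi$.

Let $L_d$ be the largest possible label. We define $L_{d-1}>\dots>L_0$ by following the list \eqref{eq:flag}:
\begin{itemize}[nosep]
\item the entry $\gamma_i$ removes $i$ from $\cB$;
\item the entry $\alpha_i$ removes $e_i$ from the basis of $U$;
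\item the entry $c_i$ removes $c_{i-1}$ from the basis of $U$.
\end{itemize}
No label lies strictly between $L_{j-1}$ and $L_j$. The last one is $L_0=(\langle c_1\rangle,\{1\})$ if $g\geq1$, and $L_0=(\langle c_1\rangle,\{0,1\})$ if $g=0$.

\emph{Claim 1.} On $Q_j$ the label is at most $L_j$. On the facets of $Q_j$ other than $Q_{j-1}$, it is never greater than or equal to $L_{j-1}$. On $\partial Q_0$ it is never equal to $L_0$.

Indeed, all classes in $U$ pair to zero with a crushed curve, and a crushed boundary component meets no anchor. Together with \eqref{eq:int}, this gives the first assertion. Each of the other facets of $Q_j$ corresponds to one of the following curves:
\begin{itemize}[nosep]
\item a curve $\gamma_i$ whose index belongs to $L_{j-1}$;
\item a curve $\alpha_i$, $c_0$, or $c_i$ with $i\geq2$, which pairs nontrivially with the class $e_i$, $c_1$ or $c_{i-1}$ respectively, and that class belongs to $L_{j-1}$;
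\item the curve $c_1$, in which case there is no anchor and $\cB=\emptyset$.
\end{itemize}
This proves the second assertion. The facets of $Q_0$ correspond to $c_0,c_1,c_2$, and the same argument applies to them.

\emph{Claim 2.} The label $L_d$ does not occur.

Suppose that it does, so that $U=V$ and every $\gamma_i$ meets an anchor. If $g\geq1$, then some loop in $\Sigma^\circ_\xi$ has odd intersection number with $c_1$. This loop meets every anchor, so there is only one anchor. If $g=0$, then $c_1$ separates $\gamma_0$ from the other boundary components, so every anchor meets $\gamma_0$. In both cases the arcs in $\Sigma^\circ_\xi$ connect all boundary components. Together with the loops they span $H_1(\Sigma_\xi,\partial\Sigma_\xi)$. So the rank is $\beta$, contrary to step (III).

\emph{Claim 3.} If the label is strictly less than $L_0$, then the rank is $0$.

Otherwise some component of $\Sigma_\xi^\circ$ contains a loop and a relative cycle with odd intersection number. The loop is nonzero in $U\subset\langle c_1\rangle$. So $U=\langle c_1\rangle$ and the component is an anchor. Since $c_1\cdot c_1=0$, the relative cycle is an arc, and so $\cB\neq\emptyset$. If $g=0$, this arc joins $\gamma_0$ to another boundary component. In both cases the label equals $L_0$, which proves the claim.

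Let $A_j\subset P$ be the compact set where the label is at most $L_j$, and let $B_j\subset A_j$ be the compact subset where it differs from $L_j$. We use \v Cech homology with coefficients in $\Z_2$, which is exact and satisfies strong excision on compact pairs. By Claim~1, $Q_j$ defines a class
\[
[Q_j]\in\check H_{4+j}(A_j,B_j).
\]
Let $S$ be the set where the label equals $L_{j-1}$. No label lies strictly between $L_{j-1}$ and $L_j$, so $S$ is open in $B_j$. The connecting homomorphism and excision give a map
\[
\check H_{4+j}(A_j,B_j)\longrightarrow\check H_{3+j}(B_j,B_j\setminus S)\cong\check H_{3+j}(A_{j-1},B_{j-1}).
\]
By Claim~1, all facets of $Q_j$ other than $Q_{j-1}$ miss $S$. So this map sends $[Q_j]$ to $[Q_{j-1}]$. By Claim~2, $A_d=B_d$, and hence $[Q_d]=0$. It follows that $[Q_0]=0$.

Put $Y=B_0\cup(\RP^4\setminus\operatorname{int}Q_0)$. The fundamental class of $\RP^4$ has the same image in $\check H_4(X,Y)$ as $[Q_0]$, namely zero. It therefore comes from $\check H_4(Y)$, and so $\lambda^4\neq0$ on every neighbourhood of $Y$.

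By step (II) and Claim~3, all members of $\Phi$ over $Y$ have rank $0$. By Corollary~\ref{cor:crush}, a further deformation achieves rank $0$ over a polyhedral neighbourhood $Y'$ of $Y$. We have obtained a family of rank $0$ in $\B^3$ on which $\lambda^4\neq0$.

Let $\omega_4$ denote the infimum of the maximal area over all families of relative cycles with $\lambda^4\neq0$. For the Euclidean ball, $\omega_4>\pi$ by \cite[Theorem~1.3]{KS}. Moreover, the Euclidean ball satisfies $(\mathrm U_{L''})$ for every $L''$.

Apply Theorem~\ref{thm:minmax} to our family over $Y'$, in generic metrics converging to the Euclidean one. We obtain free boundary minimal surfaces whose areas are bounded, and have lower limit at least $\omega_4$. They are discs by Lemma~\ref{lem:lift}(i). By fact (c), they subconverge to a free boundary minimal disc of area greater than $\pi$ in the Euclidean ball. This contradicts Nitsche's theorem \cite{Nitsche} that every such disc is equatorial, and completes the proof of Theorem~\ref{thm:ball}.\qed

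\section{Cylindrical ends}\label{sec:ends}

In this section we prove Theorem~\ref{thm:main}. Let $\Gamma$ be a connected, two-sided stable minimal surface in $M$, closed or with free boundary. Testing stability with the constant function and using the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:stable}
2\pi\chi(\Gamma)\geq\frac12\int_\Gamma\bigl(\operatorname{Scal}_M+|A|^2\bigr)+\int_{\partial\Gamma}H_{\partial M}.
\end{equation}
The inequality is strict because $\Gamma$ is strictly stable. So $\Gamma$ is a sphere, or a disc of bounded boundary length.

\subsection{The core}

As in \cite{SSWZ}, we first run the mean curvature flow from $\partial M$. Let $M_0$ be a component of the metric completion of the region that it sweeps out. By \cite[\S11]{W00}, $M_0$ is a compact manifold whose boundary consists of a part of $\partial M$ and of two-sided stable minimal surfaces. The latter are spheres by \eqref{eq:stable}. By the avoidance principle, no nonzero stationary varifold is supported in the interior of $M_0$. By Meeks--Simon--Yau \cite{MSY}, $M_0$ is then a handlebody with finitely many balls removed.

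Stable discs in $M_0$ have bounded curvature \cite{GLZ}. They keep a definite distance from the boundary spheres, since otherwise they would contain a closed graph over one of them. The isoperimetric inequality of \cite{W09} therefore bounds their area by a multiple of their boundary length. So they form a compact set, which is finite by strict stability.

Cut $M_0$ along a maximal collection of pairwise disjoint stable discs, and let $N$ be one of the pieces. It is again a handlebody with balls removed. We call the spheres and the cut discs in $\partial N$ its \emph{faces}. By maximality, no two-sided stable free boundary minimal surface in $N$ avoids the faces.

We claim that the handlebody has genus zero. Otherwise there is a disc with boundary in $\partial M$ which is nonzero in $H_2(N,\partial N;\Z)$. Minimise area in its class in $H_2(N,N\cap\partial M;\Z)$, using the faces as barriers. The minimiser has a component which is not a face. This component is two-sided, stable and disjoint from the faces, which is impossible. Hence capping off all faces turns $N$ into a ball $\hat N$.

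\subsection{The ends}

Let $\Gamma$ be a face. By strict stability, a neighbourhood of $\Gamma$ is foliated by surfaces which meet $\partial M$ orthogonally and whose mean curvature vectors point towards $\Gamma$. Following the normal trajectories, we write the metric as
\[
\phi^2ds^2+e^{u}k_s\qquad\text{on }\Gamma\times\left]-2\rho,2\rho\right[ .
\]
Here $N$ lies on the side $s\leq0$, and the metrics $k_s$ have a fixed area form. Then $\partial_su<0$ for $s<0$, and $\partial_su=0$ for $s=0$.

Extend $\phi$ and $k_s$ smoothly from $\{s\leq0\}$ to all $s>0$. Do this so that they stay $C^2$-close to their values at $s=0$ on each leaf, and are independent of $s$ for $s\geq\rho$. For small $\tau>0$ let $\sigma_\tau$ be a smooth function with $0\leq\sigma_\tau'\leq1$, which equals $s$ for $s\leq-2\tau$ and equals $-\tau$ for $s\geq0$. Define $u_\tau$ by
\[
u_\tau=u\ \text{ for }s\leq-2\tau,\qquad \partial_su_\tau(\cdot,s)=(\partial_su)(\cdot,\sigma_\tau(s)).
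\]
We use the metric $\phi^2ds^2+e^{u_\tau}k_s$ for $s\leq\tau^{-1/2}$. On $\{s\geq0\}$ we have $\partial_su_\tau=O(\tau)$, so $u_\tau$ changes there by only $O(\tau^{1/2})$.

The mean curvature of the lateral boundary is the geodesic curvature of the boundary of the leaf plus the conormal derivative of $\log\phi$. It involves no $s$-derivatives, so it stays positive.

Beyond $s=\tau^{-1/2}$ we continue with any path of leaf metrics whose area element strictly decreases. We end with a tiny Euclidean ball foliated by concentric spheres if $\Gamma$ is a sphere. If $\Gamma$ is a disc, we end with a tiny piece of $\B^3$ foliated by spherical caps orthogonal to $\partial\B^3$. On this part we choose $\phi$ with a large conormal derivative, which keeps the boundary strictly mean convex.

Doing this at every face gives a metric $g_\tau$ on $\hat N$ with strictly mean convex boundary. We call the regions $\{s\geq-\rho\}$ the \emph{ends}. Their leaves have area bounded independently of $\tau$, and their mean curvature vectors point strictly towards the tip. Outside the regions $\{s\geq-2\tau\}$, the metric $g_\tau$ is the original one.

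\begin{lemma}\label{lem:width}
The disc width of $(\hat N,g_\tau)$ is at most a constant $W_0$ independent of $\tau$.
\end{lemma}

\begin{proof}
Start with a tiny half-sphere at a point of $\partial M$. Expand it through the complement of the ends until it consists of the leaves $\{s=-\rho\}$, joined to another tiny half-sphere by thin tubes. For disc faces we use half-tubes along the boundary. This path of discs does not depend on $\tau$.

Then treat one end at a time: move its leaf to the tip, prolonging the tube behind it, and retract the tube. Finally shrink the remaining half-sphere. The tubes can be given arbitrarily small area, so all these discs have uniformly bounded area. Isotopy extension provides the diffeomorphisms $\Theta_t$.
\end{proof}

\begin{lemma}\label{lem:confine}
Given $L$, the following holds for all small $\tau$. Every stationary integral varifold with free boundary in $(\hat N,g_\tau)$ which has mass at most $L$ avoids the regions $\{s\geq-2\tau\}$.
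\end{lemma}

\begin{proof}
Suppose not. Then there are such varifolds $V_\tau$, with connected supports and $\tau\to0$, which meet $\{s\geq-2\tau\}$ in some fixed end. The support of $V_\tau$ cannot lie inside an end. Indeed, at a minimum point of $s$ the leaf would be a strict barrier, contrary to the maximum principle \cite{W10,LZ}. So each support also meets the complement of the ends.

Up to $s=\tau^{-1/2}$, the metrics $g_\tau$ have uniformly bounded geometry. They converge in $C^1_{\mathrm{loc}}$ to a metric which equals the original one on $N$ and in which all leaves with $s\geq0$ are minimal. By the monotonicity formula the supports have bounded diameter. They subconverge in Hausdorff distance to the support of a stationary integral varifold $V$. This support is compact and connected, and it meets the closure of the complement of the ends.

Let $s_*\geq0$ be the maximum of $s$ on the support of $V$ in the given end. If $s_*>0$, the limit metric is smooth near the leaf $\{s=s_*\}$. If $s_*=0$, then in this end $V$ lies in $\{s\leq0\}$, where the limit metric agrees with the smooth original one to first order. In both cases $V$ lies on one side of a minimal leaf in a smooth metric, and touches that leaf. By the strong maximum principle for varifolds (\cite{W10}, and \cite{Wang} with free boundary), the leaf is a connected component of the support of $V$. This is a contradiction.
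\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L=2W_0+1$, and fix $\tau$ as in Lemma~\ref{lem:confine}. Every stationary integral varifold of mass at most $L$ in $(\hat N,g_\tau)$ then lies in $N$, away from the faces, where the metric is the original one. That region contains no two-sided stable free boundary minimal surface, and its interior supports no nonzero stationary varifold. Since all properly embedded surfaces in a ball are two-sided, $(\hat N,g_\tau)$ satisfies $(\mathrm U_L)$.

By Lemma~\ref{lem:width} and Theorem~\ref{thm:ball}, $(\hat N,g_\tau)$ contains a free boundary minimal surface of every type, with area at most $\Lambda:=2W_0$. By Lemma~\ref{lem:confine}, each of these is a properly embedded free boundary minimal surface in $M$.
\end{proof}

\end{document}
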